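\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amsthm,amssymb,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pm}{\mathbb{P}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\vv}{\mathsf{v}}
\newcommand{\PP}{\mathsf{P}}
\newcommand{\one}{\mathbf{1}}

\title{Scaling limits of the randomly forced Burgers equation\\ in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the inviscid Burgers equation on $\R^d$ with a spacetime-homogeneous Poisson forcing of fixed strength. We show that it has non-degenerate KPZ scaling limits for every $d\ge1$. Along a set of scales of positive logarithmic density, the rescaled action is precompact. Every limit point is a continuous, non-Gaussian random directed metric with independent increments in time and the Galilean symmetries of the directed landscape. The rescaled solutions converge to the Markov evolution that it generates. At these scales the KPZ relation between fluctuations and wandering holds up to constants, and it holds for the upper exponents with no unproved hypothesis. We do not prove that the limit is unique.
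\end{abstract}

\section{Introduction}

\subsection*{The Burgers equation with Poisson forcing}

Fix $d\ge1$. Let $\Pi$ be a Poisson process of unit intensity on $\R\times\R^d$, whose points $z$ carry independent exponential marks $\omega_z$ of mean one. We study the Hamilton--Jacobi equation written formally as
\begin{equation}\label{eq:HJ}
\partial_t h=\frac12|\nabla h|^2+\sum_{z=(s,y)\in\Pi}\omega_z\,\delta(t-s)\,\one\{x=y\},\qquad t>0,\ x\in\R^d .
\end{equation}
This is an inviscid KPZ equation \cite{KPZ}, and $u=-\nabla h$ solves the Burgers equation with a potential force. The forcing is that of Bakhtin, Cator and Khanin \cite{BCK}, with random amplitudes. As in that paper, solutions are defined variationally. For $p=(s,x)$ and $q=(r,y)$ with $s<r$, set
\begin{equation}\label{eq:A}
A(p,q)=\sup_\gamma\Big\{\sum_{\substack{\tau\in(s,r]\\ (\tau,\gamma(\tau))\in\Pi}}\omega_{(\tau,\gamma(\tau))}-\frac12\int_s^r|\dot\gamma|^2\Big\},
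\end{equation}
where $\gamma$ runs over absolutely continuous paths from $p$ to $q$. The solution with initial condition $h_0$ is
\[
h(r,y)=\sup_x\,[h_0(x)+A(0,x;r,y)].
\]

We write $A_t=A(0,0;t,0)$. By Lemma~\ref{lem:basic} below, the supremum in \eqref{eq:A} is attained and $0\le\E A_t\le Ct$. By superadditivity, $\vv=\lim_{t\to\infty}\E A_t/t$ exists and $\E A_t\le\vv t$. We remove the deterministic part of $A$ by setting
\[
S(p,q)=A(p,q)+\PP(p,q)-\vv(r-s),\qquad \PP(p,q)=\frac{|x-y|^2}{2(r-s)} .
\]
The shears $(s,x)\mapsto(s,x+as)$ preserve the law of the forcing, and hence that of the field $S$. In particular, the law of $S(p,q)$ depends only on the \emph{duration} $r-s$. We abbreviate $S_t=A_t-\vv t$.

\subsection*{Scaling limits: existence and non-degeneracy}

Dunlap, Graham and Ryzhik \cite{DGR} constructed and classified stationary solutions of a stochastic Burgers equation on the line. They point to KPZ universality as a motivation for this line of work. They also expect that, with strong noise, the height fluctuations grow in higher dimensions as well. The question behind both remarks, discussed at length in \cite{BK}, is what a randomly forced Burgers equation looks like at large scales. For $d=1$ the expected answer is the KPZ fixed point \cite{MQR} and the directed landscape \cite{DOV}, which were constructed from exactly solvable models. For $d\ge2$ there are no such models. To our knowledge, it has not been shown that a continuous, non-Gaussian limit exists at fixed noise strength, even along a subsequence. Our main result provides such limits.

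Let $\sigma(t)=(\Var A_t)^{1/2}$ and $\ell(t)=\sqrt{t\sigma(t)}$. On $\cD=\{(s,x;r,y):s<r\}$ define
\[
\mathcal L_t(s,x;r,y)=\frac{A(ts,\ell(t)x;tr,\ell(t)y)-\vv t(r-s)}{\sigma(t)} .
\]
Let $\cD_K\subset\cD$ be the compact set where $|s|,|r|,|x|,|y|\le K$ and $r-s\ge1/K$. We say that a sequence of fields \emph{converges} if it can be coupled with the limit so that, almost surely, it converges uniformly on every $\cD_K$. A set $\cT$ has \emph{positive logarithmic density} if
\[
\liminf_{T\to\infty}\frac1{\log T}\int_{\cT\cap[1,T]}\frac{dt}{t}>0 .
\]

\begin{thm}\label{thm:main}
For every $d\ge1$ there is a set $\cT\subset[1,\infty)$ of positive logarithmic density with the following property. Every sequence in $\cT$ tending to infinity has a subsequence along which $\mathcal L_t$ converges to a random field $\fL$. For any such limit, write $\fS=\fL+\PP$ and $\fS_\theta=\fS(0,0;\theta,0)$. Then:
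\begin{enumerate}[label=\textup{(P\arabic*)},leftmargin=1.4cm]
\item\label{P1} Regularity: $\fL$ is almost surely locally H\"older continuous on $\cD$, and $\sup_{\cD_K}|\fL|$ has all exponential moments.
\item\label{P2} Composition: almost surely, for all $s<\tau<r$ and all $x,y$,
\[
\fL(s,x;r,y)=\max_{z\in\R^d}\,[\fL(s,x;\tau,z)+\fL(\tau,z;r,y)].
\]
\item\label{P3} Locality: the restrictions of $\fL$ to disjoint time intervals are independent. The restrictions to $\cD_K$ and to its spatial translate by $z$ have a joint law within total variation distance $C_Ke^{-c_K|z|^2}$ of the product of its marginals.
\item\label{P4} Symmetry: the law of $\fS$ is invariant under spacetime translations, orthogonal maps of $\R^d$, shears, and time reversal.
\item\label{P5} Non-degeneracy: $\Var\fS_1=1$. For every $\theta>0$ we have $\Var\fS_\theta>0$ and $\E\fS_\theta<0$, and $y\mapsto\fS(0,0;\theta,y)$ is not almost surely constant. The field $\fL$ is not Gaussian.
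\end{enumerate}
\end{thm}

Properties \ref{P2} and \ref{P3} say that $\fL$ generates a Markov evolution of height functions. This evolution is the large-scale limit of \eqref{eq:HJ}.

\begin{thm}\label{thm:height}
Suppose that $t_n\in\cT$ tend to infinity and $\mathcal L_{t_n}\to\fL$. Let $f_n$ be continuous functions converging locally uniformly to $f$, with $f_n(x)\le C(1+|x|)$. Let $h_n$ solve \eqref{eq:HJ} with initial condition $\sigma(t_n)f_n(\cdot/\ell(t_n))$. Then
\[
\frac{h_n(t_nr,\ell(t_n)y)-\vv t_nr}{\sigma(t_n)}\longrightarrow\max_x\,[f(x)+\fL(0,x;r,y)]
\]
in law, locally uniformly in $(r,y)\in(0,\infty)\times\R^d$.
\end{thm}

The lengths used in the rescaling are the natural ones. Let $\Delta(t)=\vv t-\E A_t$ be the non-random fluctuation. Let $w(t)=\E\max_{[0,t]}|\gamma_t|$ be the wandering of the maximizer $\gamma_t$ for $A_t$.

\begin{thm}\label{thm:relations}
There are $c,C>0$ such that, for all large $t\in\cT$ and all $u>0$,
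\[
c\sigma(t)\le\Delta(t)\le C\sigma(t),\qquad c\,\ell(t)\le w(t)\le C\ell(t),\qquad \Pm(|A_t-\vv t|>u\sigma(t))\le2e^{-cu}.
\]
Moreover, with $t$ ranging over all of $[1,\infty)$,
\[
\limsup_{t\to\infty}\frac{\log\sigma(t)}{\log t}=\limsup_{t\to\infty}\frac{\log\Delta(t)}{\log t}=2\limsup_{t\to\infty}\frac{\log w(t)}{\log t}-1>0 .
\]
\end{thm}

Finally, some limits have a well-defined growth exponent, which is the same at small and at large scales.

\begin{prop}\label{prop:exponent}
There are a limit as in Theorem~\ref{thm:main} and a number $\chi_*>0$ such that
$\sup_{\theta'\le\theta}(\Var\fS_{\theta'})^{1/2}=\theta^{\chi_*+o(1)}$, both as $\theta\to0$ and as $\theta\to\infty$.
\end{prop}

Let us say what we do not prove. We do not show that the limit is unique or exactly self-similar, or that $\cT$ contains all large scales. We also do not treat the viscous equation with Gaussian forcing considered in \cite{DGR}.

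The known limits in higher dimensions concern weak noise. For $d\ge3$ and small coupling, the KPZ equation has Gaussian limits \cite{MU,DGRZ}. For $d=2$, non-Gaussian limits appear when the coupling is sent to zero in a critical window \cite{CSZ,Betal}. In high dimensions, even the persistence of nontrivial strong-coupling scaling is debated in the physics literature; see \cite{MMCR}.

The closest rigorous work is on first-passage percolation. Chatterjee \cite{Cha} and Auffinger and Damron \cite{AD} proved the KPZ relation, assuming that the exponents exist in a strong sense. Basu, Sidoravicius and Sly \cite{BSS1} proved scaling relations up to constants for rotationally invariant planar models. Power savings in the variance were obtained in the plane in \cite{BSS2}, and in all dimensions by Armstrong and Bou-Rabee \cite{ABR}. Theorem~\ref{thm:main} is analogous to the tightness theorem for Liouville first-passage percolation \cite{DDDF}, which also constructs a random geometry without identifying its exponent.

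\subsection*{Shear invariance, record scales, and compactness}

We measure fluctuations in the norm $\|X\|=\inf\{a>0:\E e^{|X|/a}\le2\}$. For a small $\eps>0$, we set
\begin{equation}\label{eq:Q}
Q(t)=\sup_{1\le s\le t}(t/s)^\eps\,\|S_s\| .
\end{equation}
The idea of such a regularized scale, and of working at its record points, comes from \cite{BSS1}. Exponential moments are used to control many pairs of points at once in \cite{ABR} as well.

In units of $Q(t)$, the fluctuations at shorter durations are polynomially small by definition. Shear invariance lets us apply this one-point information along segments of any slope, through the following inequality. Let $p=p_0,\dots,p_m=q$ have increasing times $r_j$, and let $\phi_j$ be the spatial displacement of $p_j$ from the straight segment joining $p$ to $q$. Concatenating paths gives
\begin{equation}\label{eq:polygon}
S(p,q)\ge\sum_{j=1}^mS(p_{j-1},p_j)-\sum_{j=1}^m\frac{|\phi_j-\phi_{j-1}|^2}{2(r_j-r_{j-1})},
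\end{equation}
with equality when the $p_j$ lie on a maximizer. Chaining with \eqref{eq:polygon} shows that the fields normalized by $Q(t)$ are precompact at \emph{all} scales.

These limits could still be trivial. At a record scale, where $\|S_t\|$ is comparable to $Q(t)$, we exclude three kinds of degeneracy. First, the norm $\|S_t\|$ cannot be carried by rare events, because concatenating short time slabs gives uniform exponential moments of every order. Second, the limit cannot be a deterministic drift, by a finite-size criterion in the spirit of Alexander \cite{Ale}. Third, the limit cannot be constant in space, because the forcing is independent in disjoint regions.

\subsection*{Constraints along a maximizer and the existence of records}

It remains to know that record scales exist, which means that $\sigma(t)$ must grow like a power of $t$. The classical lower bounds \cite{NP,Elb} are logarithmic and planar, so we prove the bound that we need.

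Given the maximizer and the marks off it, the marks along it are independent exponentials conditioned on a lower bound for the sum over each interval. Removing the constraints that cross one point of the path increases the probability by at most a polynomial factor, since there are only polynomially many places for that point. We show that this is incompatible with a small variance. If the variance is small, an entropy pigeonhole over scales, a device familiar from \cite{Hoc}, shows that at most scales weight can be moved between neighboring blocks at almost no cost. Once the crossing constraints are removed, we can then lower the weight near the cut at each such scale. Each scale gains a large factor in probability, and the product of these gains is too large.

\subsection*{Organization of the paper}

In Section~\ref{sec:constraints} we prove the variance bound for exponential variables under interval constraints. In Section~\ref{sec:growth} we apply it to $A_t$. In Section~\ref{sec:compact} we prove uniform bounds and precompactness at all scales. In Section~\ref{sec:nondeg} we show that the limits along record scales are non-degenerate, and prove the results stated above. Appendix~\ref{app} contains the proof of a monotone transport lemma.

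\section{Exponential variables under interval constraints}\label{sec:constraints}

This section does not involve the Burgers equation. Let $\nu$ be the law of $n$ independent mean-one exponential variables $y=(y_1,\dots,y_n)$. For each nonempty interval $J\subset\{1,\dots,n\}$, let $Y_J=\sum_{i\in J}y_i$ and fix a threshold $c_J\in[-\infty,\infty)$. Define
\[
U=\{y:Y_J\ge c_J\text{ for all }J\},\qquad U_s=\{y:Y_J\ge c_J\text{ for all }J\not\ni s\}.
\]
We set $\mu=\nu(\,\cdot\mid U)$, $F=y_1+\dots+y_n$, and $R=\max_s\nu(U_s)/\nu(U)$.

\begin{prop}\label{prop:variance}
For every $\beta\ge1$ there are $\kappa>0$ and $n_0$ such that, for all $n\ge n_0$ and all choices of thresholds, $R\le n^\beta$ implies $\Var_\mu F\ge n^\kappa$.
\end{prop}

For an interval $I$, let $\cG_I$ be generated by $(y_i)_{i\notin I}$. Under $\mu$, let $H(I)$ be the averaged conditional differential entropy of $F$ given $\cG_I$. Let $\varsigma_I$ be the conditional standard deviation, which is a $\cG_I$-measurable random variable. The function $H$ is increasing in $I$. Given the other coordinates, $y_i$ is a shifted exponential, so $H(\{i\})=1$. Comparison with a Gaussian then gives
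\begin{equation}\label{eq:Hrange}
1\le H(I)\le\tfrac12\log(2\pi e\Var_\mu F).
\end{equation}
We use two facts on log-concavity. Marginals and convolutions of log-concave densities are log-concave \cite{Pre}. A log-concave density on $\R$ with variance $v$ is bounded by $v^{-1/2}$ \cite[Lemma 5.5]{LV}.

\subsection{Three lemmas}

The first lemma lowers the sum over a window while controlling its partial sums. We prove it in Appendix~\ref{app}.

\begin{lem}\label{lem:transport}
Let $W$ be an interval. Restrict the law $\nu_W$ of $(y_i)_{i\in W}$ by any lower bounds on the sums over subintervals of $W$. Let $f$ be the unnormalized density of $Y_W$ under the restricted measure, and let $\nu^u$ be its conditional law given $Y_W=u$. Then $f$ is log-concave. If $a>0$ and $f(u)f(u-a)>0$, there is a map, jointly measurable in all the parameters, that sends $\nu^u$ to $\nu^{u-a}$ and lowers every initial and every terminal partial sum by an amount in $[0,a]$.
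\end{lem}

The second lemma says that if $F$ fluctuates almost as much under resampling either of two blocks as under resampling a larger one, then the sum over either block fluctuates much more.

\begin{lem}\label{lem:spread}
Let $V,V'\subset I$ be disjoint intervals with $H(I)-H(V)\le\eta$ and $H(I)-H(V')\le\eta$. Let $\zeta\in[-\infty,\infty]$ be a function of $F$ and $(y_i)_{i\notin V\cup V'}$. Then, for all $\theta>0$ and all integers $m\ge1$,
\[
\mu(|Y_V-\zeta|\le\theta\varsigma_I)\le(2m+1)\sqrt{\eta/2}+\theta\sqrt{2/m}.
\]
\end{lem}

\begin{proof}
Let $z=(y_i)_{i\notin V\cup V'}$, and let $\Sigma$ be the sum of its coordinates, so that $F=\Sigma+Y_V+Y_{V'}$. Let $F_0,F_1,\dots$ be conditionally independent samples from the law of $F$ given $\cG_I$, conditionally independent of $y$. The difference $H(I)-H(V')$ is the relative entropy of the law of $((y_i)_{i\notin V'},F)$ with respect to that of $((y_i)_{i\notin V'},F_0)$, and similarly for $V$. Write $\approx$ for closeness of laws within $\sqrt{\eta/2}$ in total variation. Pinsker's inequality gives
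\begin{equation}\label{eq:pinsker}
(z,Y_V,F)\approx(z,Y_V,F_0),\qquad(z,Y_{V'},F)\approx(z,Y_{V'},F_0).
\end{equation}
It follows that $(z,Y_{V'})\approx(z,F_1-\Sigma-Y_V)$ and $(z,Y_V)\approx(z,F_2-\Sigma-Y_{V'})$.

Markov kernels contract total variation. Applying these two relations alternately, $m$ times each, we see that the laws of $(z,Y_V)$ and $(z,Y_V+X)$ are within $2m\sqrt{\eta/2}$, where $X=\sum_{j=1}^m(F_{2j}-F_{2j-1})$. Together with \eqref{eq:pinsker}, this bounds the probability in the statement by
\[
(2m+1)\sqrt{\eta/2}+\Pm\big(|Y_V+X-\zeta(z,F_0)|\le\theta\varsigma_I\big).
\]
Given $(y,F_0)$, the variable $X$ is log-concave with variance $2m\varsigma_I^2$. Hence the last probability is at most $2\theta/\sqrt{2m}$.
\end{proof}

For the third lemma, let $V^1,W,V^2$ be consecutive intervals contained in $I$, and let $\widehat W$ be their union. Fix the coordinates in $V^1\cup V^2$. The constraints with $J\subset\widehat W$ that meet $W$ then define a density $f$ as in Lemma~\ref{lem:transport}. Set $\tau=1000\varsigma_I$ and
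\begin{equation}\label{eq:ustar}
u^*=\sup\{u: f(v)e^{v/\tau}\text{ is nondecreasing for }v\in(-\infty,u)\}.
\end{equation}
By log-concavity, $f(v)e^{v/\tau}$ is nonincreasing on $(u^*,\infty)$. Note that $u^*$ depends only on the coordinates in $V^1\cup V^2$ and those outside $I$.

\begin{lem}\label{lem:slope}
We have $\mu(Y_W\le u^*-\tau)\le0.07$.
\end{lem}

\begin{proof}
Given $\cG_W$, the density $\pi$ of $Y_W$ is proportional to $fG$, where $G(u)$ is the $\nu^u$-probability of the remaining constraints that meet $W$. Each of these is a lower bound on an initial or a terminal partial sum in $W$. By Lemma~\ref{lem:transport}, $G$ is nondecreasing on $\{f>0\}$. Thus $\pi(v)e^{v/\tau}$ is nondecreasing on $(-\infty,u^*)$.

If $v\le u^*-\tau$, then $\pi\ge\pi(v)/e$ on $[v,v+\tau)$, and so $\pi(v)\le e/\tau$. By Chebyshev's inequality, $|F-\E[F\mid\cG_I]|\le10\varsigma_I$ except with probability $0.01$. Given $\cG_W$, this event confines $Y_W$ to an interval of length $20\varsigma_I$. The probability in question is therefore at most $0.01+20e/1000<0.07$.
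\end{proof}

\subsection{Proof of Proposition~\ref{prop:variance}}

Set $M=22\beta$, $\theta=1000M$ and $m=\lceil2(100\theta)^2\rceil$. Define $\kappa$ by $(2m+1)\sqrt{12\kappa}=0.01$. We assume that $\Var_\mu F<n^\kappa$ and show that $R>n^\beta$ if $n$ is large.

\emph{Step 1: the blocks.} Let $N$ be the largest integer with $100^{2N}\le n$. For large $n$ we have $\log n\le10N$. Let $s$ be uniform on $\{1,\dots,100^{2N}\}$ and independent of $y\sim\mu$. Partition this set into consecutive blocks of length $100^i$, and let $B_i$ be the block that contains $s$. For $1\le k\le N$, put $I_k=B_{2k}$ and $I_k'=B_{2k-1}$.

We call the level $k$ \emph{admissible} if $I'_k$ is neither the first nor one of the last three of the hundred sub-blocks of $I_k$. This has probability $0.96$. In that case we have five consecutive sub-blocks of $I_k$, which we name
\[
V_k^0,\quad I_k',\quad V_k^1,\quad W_k,\quad V_k^2 .
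\]
Let $\eta_k$ be the sum of $H(I_k)-H(V)$ over $V\in\{V_k^0,V_k^1,W_k,V_k^2\}$, and put $\eta_k=0$ if $k$ is not admissible. Averaging over $s$ gives $\E\eta_k\le4\E[H(B_{2k})-H(B_{2k-1})]$. Since $H$ is increasing, these differences telescope, and \eqref{eq:Hrange} gives, for large $n$,
\begin{equation}\label{eq:pigeon}
\frac1N\sum_{k=1}^N\E\eta_k\le\frac4N\Big(\frac\kappa2\log n+\frac12\Big)\le24\kappa .
\end{equation}

\emph{Step 2: choosing the levels at which to lower.} For admissible $k$, define $\widehat W_k,f_k,\tau_k,u_k^*$ as in \eqref{eq:ustar}, with $I=I_k$. Put $a_k=M\tau_k=\theta\varsigma_{I_k}$. Let $\cC_k$ be the set of intervals that contain $V_k^1$ or $V_k^2$ and whose left endpoint lies in $I_k'$ or to its right. For inadmissible $k$, put $\cC_k=\emptyset$ and $D_k=a_k=0$.

Going down from $k=N$, we define for admissible $k$
\begin{equation}\label{eq:xi}
\xi_k=\min_{J\in\cC_k}\Big[Y_J-c_J-\sum_{l>k}D_la_l\one\{J\in\cC_l\}\Big],\qquad
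D_k=\one\{\xi_k\ge a_k,\ Y_{W_k}>u_k^*+a_k\}.
\end{equation}
By downward induction, $\xi_k\ge0$ and
\begin{equation}\label{eq:slack}
Y_J-c_J\ge\sum_kD_ka_k\one\{J\in\cC_k\}\qquad\text{for every interval }J.
\end{equation}

\emph{Step 3: most levels are chosen.} Let $J_k$ be the lexicographically first minimizer in \eqref{eq:xi}. It depends on $s$ only through $I_k'$. Fix a level $j$, and let $\mathcal B_j$ be the event that the left endpoint of $J_k$ lies in $I_j$ for some admissible $k>j$. Given $y$ and $I_k'$, the block $I_j$ is uniform among $100^{2k-1-2j}$ possibilities. Hence $\Pm(\mathcal B_j)\le0.011$.

Now fix $s$ such that $j$ is admissible. Define $\widetilde D_k$ for $k>j$ by the recursion \eqref{eq:xi}, but omit from each minimum the intervals whose left endpoint is in $I_j$. Each remaining interval either contains $I_j$ or is disjoint from it. Therefore, the variables $\widetilde D_k$ and $a_k$ with $k>j$ are functions of $F$ and the coordinates outside $I_j$. Off $\mathcal B_j$, downward induction gives $\widetilde D_k=D_k$ for all $k>j$.

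For $i=1,2$, let
\[
\widetilde\xi^{\,i}=\min_{J\in\cC_j,\ J\supset V_j^i}\Big[Y_J-c_J-\sum_{l>j}\widetilde D_la_l\one\{J\in\cC_l\}\Big].
\]Off $\mathcal B_j$ we have $\xi_j=\min(\widetilde\xi^{\,1},\widetilde\xi^{\,2})\ge0$. So if $D_j=0$ and $\mathcal B_j$ does not occur, then one of the following holds:
\[
Y_{W_j}\le u_j^*-\tau_j,\qquad|Y_{W_j}-u_j^*|\le a_j,\qquad|\widetilde\xi^{\,1}|\le a_j,\qquad|\widetilde\xi^{\,2}|\le a_j .
\]
Lemma~\ref{lem:slope} bounds the first event. Lemma~\ref{lem:spread}, with $V=W_j$ and $V'=V_j^0$, bounds the second. The intervals in the definition of $\widetilde\xi^{\,i}$ contain $V_j^i$ and avoid $V_j^0$. Thus $\widetilde\xi^{\,i}=Y_{V_j^i}-\zeta$, where $\zeta$ is a function of $F$ and the coordinates outside $V_j^i\cup V_j^0$. So Lemma~\ref{lem:spread} also bounds the last two events.

Averaging over $s$ and $j$, and using \eqref{eq:pigeon} and Jensen's inequality, we get
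\[
\frac1N\sum_{j=1}^N\Pm(D_j=0)\le0.04+0.011+0.07+3\big[(2m+1)\sqrt{12\kappa}+0.01\big]<\frac14 .
\]
Hence $\sum_kD_k\ge N/2$ with probability at least $1/2$. We may therefore fix a site $s$ and a set $\mathcal K$ of at least $N/2$ admissible levels such that
\begin{equation}\label{eq:E}
E=\{y\in U:\ D_k=\one\{k\in\mathcal K\}\text{ for all }k\}\quad\text{satisfies}\quad\nu(E)\ge2^{-N-1}\nu(U).
\end{equation}

\emph{Step 4: lowering.} For $k\in\mathcal K$, let $E_k$ be the event that the constraints with $J\subset\widehat W_k$ hold, $f_k(Y_{W_k})>0$, and $Y_{W_k}>u_k^*+a_k$. On $E_k$ we have
\[
f_k(Y_{W_k}-a_k)\ge e^Mf_k(Y_{W_k}).
\]
Let $T_k$ be the map of Lemma~\ref{lem:transport} that lowers $Y_{W_k}$ by $a_k$. Let $\Theta y$ be obtained from $y$ by replacing the coordinates in $W_k$ with $T_k(y)$, simultaneously for all $k\in\mathcal K$. This is defined for almost every $y\in E$.

We claim that $\Theta y\in U_s$. Intervals to the left of $s$ are unaffected. Let $J$ lie to the right of $s$. The sets $\widehat W_k$ are disjoint, so if $J$ is contained in one of them, its constraint is preserved by construction. Otherwise, whenever $J$ meets $W_k$, it belongs to $\cC_k$ and meets $W_k$ in an initial or a terminal segment. Thus $Y_J$ drops by at most $\sum_{k\in\mathcal K}a_k\one\{J\in\cC_k\}$, and the constraint survives by \eqref{eq:slack}.

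Next, we bound the image of $\nu|_E$ under $\Theta$. With the coordinates outside $W_k$ fixed, $T_k$ maps $\one_{E_k}\nu_{W_k}$ to a measure bounded by
\[
e^{-M}\int f_k(u-a_k)\,\nu^{u-a_k}\,du\le e^{-M}\nu_{W_k}.
\]
Both $E_k$ and $T_k$ depend only on the coordinates in $\widehat W_k$ and those outside $I_k$. In particular, they do not depend on the coordinates in $W_j$ for $j<k$. We use $\one_E\le\prod_{k\in\mathcal K}\one_{E_k}$ and integrate over the windows in increasing order of $k$. This shows that the image of $\nu|_E$ is bounded by $e^{-M|\mathcal K|}\nu$. As the image is carried by $U_s$, \eqref{eq:E} gives
\[
R\ge\frac{\nu(U_s)}{\nu(U)}\ge e^{MN/2}\,2^{-N-1}>e^{10\beta N}\ge n^\beta .
\]
This completes the proof.\qed

\section{Growth of the fluctuations}\label{sec:growth}

In this section, we apply Proposition~\ref{prop:variance} to the marks along a maximizer. From now on, the constants $c,C>0$ may depend on $d$ and may change from line to line.

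A \emph{chain} from $p$ to $q$ is a finite sequence of points of $\Pi$ with increasing times in $(s,r]$. Its \emph{value} is the sum of its marks minus the kinetic energy of the polygon from $p$ to $q$ through it. Then $A(p,q)$ is the supremum of the values of chains.

\begin{lem}\label{lem:basic}
We have $\E e^{A_t/2}\le e^{Ct}$ for all $t>0$. Almost surely, the supremum in \eqref{eq:A} is attained for all $p$ and $q$. With probability tending to one as $t\to\infty$, the optimal chain for $A_t$ has at least $\sqrt t$ points and lies in the cylinder $\Lambda_t=[0,t]\times\{|x|\le Ct\}$.
\end{lem}

\begin{proof}
Consider chains from $(0,0)$ to $(t,0)$, and let $\operatorname{len}$ be the spatial length of the polygon up to the last point of the chain. We have $\E e^{\omega/2}=2$ and
\[
\int e^{-|x|^2/(4\tau)+|x|}\,dx\le(8\pi\tau)^{d/2}e^{2\tau}\le Ce^{3\tau}.
\]
Dropping the kinetic energy of the last segment and using the Mecke formula, we get
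\begin{equation}\label{eq:first}
\E\sum_{\text{chains}}e^{\text{value}/2+\operatorname{len}}\le e^{3t}\sum_{n\ge0}\frac{(Ct)^n}{n!}\le e^{Ct}.
\end{equation}
This gives the first claim. It also shows that only finitely many chains have value above any given level. A chain between arbitrary points extends, at a bounded cost, to a chain between two points $(-k,0)$ and $(k,0)$ with $k$ an integer. So the supremum is always attained.

Since $A_t\ge0$, \eqref{eq:first} confines the optimal chain to $\Lambda_t$ with probability at least $1-e^{-t}$. With probability $1-O(1/t)$, all marks in $\Lambda_t$ are at most $(d+2)\log t$. Finally, the box $[k+\frac13,k+\frac23]\times\{|x|\le1\}$ contains a point with mark at least $4$ with a fixed positive probability, independently over $k\in\Z$. Visiting this point from $(k,0)$ and returning to $(k+1,0)$ costs at most $3$. Hence $A_t\ge ct$ with probability tending to one, and the optimal chain then has at least $ct/\log t$ points.
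\end{proof}

\begin{prop}\label{prop:growth}
There is $\eps=\eps(d)\in(0,1/4]$ such that $\sigma(t)\ge t^{2\eps}$ for all large $t$.
\end{prop}

\begin{proof}
Condition on the locations of the points of $\Pi$. Almost surely, distinct chains with the same endpoints have distinct values. Fix a chain $\mathbf z=(z_1,\dots,z_n)$, and put $z_0=(0,0)$ and $z_{n+1}=(t,0)$. Let $y$ be the marks on $\mathbf z$, and let $\omega^{\mathbf z}$ be all the other marks.

A \emph{detour} replaces $z_a,\dots,z_b$ by a chain from $z_{a-1}$ to $z_{b+1}$ that uses no point of $\mathbf z$. Here, $1\le a\le b+1\le n+1$. Every other chain is obtained from $\mathbf z$ by a family of non-overlapping detours. Hence $\mathbf z$ is optimal if and only if no detour increases its value. For $a=b+1$ this condition involves only $\omega^{\mathbf z}$, and we call $\mathbf z$ \emph{viable} if it holds for all such $a$. For $J=\{a,\dots,b\}$ with $a\le b$, the condition reads $Y_J\ge c_J$, where $c_J<\infty$ depends only on $\omega^{\mathbf z}$ and the locations.

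Thus, given the locations, the optimal chain $\mathbf z^*$, and $\omega^{\mathbf z^*}$, the marks on $\mathbf z^*$ have the law $\mu$ of Section~\ref{sec:constraints}. Under this conditioning, $A_t$ equals $F$ plus a constant. Let $R$ be the corresponding ratio, with $R=0$ for the empty chain.

Suppose that $\mathbf z$ is viable and $y\in U_s$. Then the two pieces of $\mathbf z$ are the optimal chains from $z_0$ to $z_s$ and from $z_s$ to $z_{n+1}$. So the point $z_s$ determines the pair $(\mathbf z,s)$. It follows that
\begin{align*}
\E[R;\ \mathbf z^*\subset\Lambda_t]&=\E\sum_{\text{viable }\mathbf z\subset\Lambda_t}\nu(U)R\ \le\ \E\sum_{\text{viable }\mathbf z\subset\Lambda_t}\ \sum_s\one\{y\in U_s\}\\
&\le\E|\Pi\cap\Lambda_t|\le Ct^{d+1}.
\end{align*}
By Lemma~\ref{lem:basic} and Markov's inequality, for large $t$ we have $n\ge\sqrt t$ and $R\le t^{d+2}\le n^{2d+4}$ with probability at least $1/2$. On this event, Proposition~\ref{prop:variance} with $\beta=2d+4$ shows that the conditional variance of $A_t$ is at least $t^{\kappa/2}$. Hence $\Var A_t\ge\frac12t^{\kappa/2}$.
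\end{proof}

\section{Uniform bounds and compactness}\label{sec:compact}

We fix $\eps$ as in Proposition~\ref{prop:growth} and define $Q$ by \eqref{eq:Q}. It is finite by Lemma~\ref{lem:basic}, and $Q(t)\ge t^\eps\|S_1\|\ge ct^\eps$. In this section, we rescale by $Q(t)$ rather than $\sigma(t)$, and set
\[
S^t(s,x;r,y)=Q(t)^{-1}S\big(ts,\sqrt{tQ(t)}\,x;tr,\sqrt{tQ(t)}\,y\big),\qquad L^t=S^t-\PP .
\]
The field $S^t$ also satisfies \eqref{eq:polygon}. If $p,q$ have duration $\theta$, then
\begin{equation}\label{eq:onepoint}
\Pm(|S^t(p,q)|>\theta^\eps u)\le2e^{-u}\quad\text{if }1/t\le\theta\le1,\qquad S^t(p,q)\ge-Ct^{-\eps}\quad\text{if }\theta\le6/t .
\end{equation}
The first bound is the definition of $Q$. The second comes from using the straight path in \eqref{eq:A}. All times, positions and paths below are in rescaled units.

\subsection{Uniform bounds}

We first make \eqref{eq:onepoint} uniform over a short slab.

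\begin{lem}\label{lem:slab}
There is a constant $C$ with the following property. If $8/t\le\eta\le1/8$, there is a random variable $\Xi\ge0$, depending only on the forcing at times in $[-2\eta,5\eta]$, such that $\E e^{\Xi/2}\le C$ and
\begin{equation}\label{eq:slab}
|S^t(s,x;r,y)|\le C\eta^\eps\Big[\Xi+\log\Big(2+\frac{|x|+|y|}\eta\Big)\Big]
\end{equation}
for all $x,y\in\R^d$ and all $s,r\in[0,3\eta]$ with $r-s\ge\eta$.
\end{lem}

\begin{proof}
Let $\delta_k=2^{-k}\eta$, and let $k_0\ge3$ be the largest $k$ with $\delta_k\ge1/t$. A \emph{grid pair of level} $k$ consists of two points $p=(s,\delta_ki)$ and $q=(r,\delta_kj)$ of $\delta_k\Z^{1+d}$, with times in $[-2\eta,5\eta]$ and duration in $[\delta_k,56\delta_k]$. Let $\Xi$ be the least $u\ge0$ such that
\begin{equation}\label{eq:grid}
|S^t(p,q)|\le(r-s)^\eps\big[u+(2d+3)\log(2^k+|i|+|j|)\big]
\end{equation}
for all grid pairs of all levels $3\le k\le k_0$. By \eqref{eq:onepoint},
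\[
\Pm(\Xi>u)\le Ce^{-u}\sum_k2^k\sum_{i,j\in\Z^d}(2^k+|i|+|j|)^{-2d-3}\le Ce^{-u}.
\]

We first prove the lower bound in \eqref{eq:slab}, for all $p,q$ with times in $[-2\eta,5\eta]$ and duration in $[\eta,3\eta]$. For $3\le k\le k_0$, choose $p_k\in\delta_k\Z^{1+d}$ with time in $[s+2\delta_k,s+3\delta_k)$ and position within $\sqrt d\,\delta_k$ of the segment from $p$ to $q$. Choose $q_k$ symmetrically near $q$. We apply \eqref{eq:polygon} to
\[
p,\ p_{k_0},\ \dots,\ p_3,\ q_3,\ \dots,\ q_{k_0},\ q .
\]
The pairs $(p_{k+1},p_k)$ and $(q_k,q_{k+1})$ are grid pairs of level $k+1$, and $(p_3,q_3)$ is a grid pair of level $3$. The two end pieces have duration less than $6/t$, so each contributes at least $-Ct^{-\eps}\ge-C\eta^\eps$. The kinetic terms in \eqref{eq:polygon} add up to at most $C\sum_k\delta_k\le C\eta^\eps$. By \eqref{eq:grid},
\[
S^t(p,q)\ge-C\sum_{k\ge3}\delta_k^\eps\Big[\Xi+k+\log\Big(1+\frac{|x|+|y|}\eta\Big)\Big]-C\eta^\eps,
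\]
which is the lower bound.

For the upper bound, extend the segment from $p$ to $q$ to a line. Choose $p^-,q^+\in\delta_3\Z^{1+d}$ within spatial distance $\sqrt d\,\delta_3$ of this line, with times in $(s-2\eta,s-\eta]$ and $[r+\eta,r+2\eta)$, respectively. Their positions are bounded by $C(|x|+|y|+\eta)$, and they form a grid pair of level $3$. By \eqref{eq:polygon},
\[
S^t(p,q)\le S^t(p^-,q^+)-S^t(p^-,p)-S^t(q,q^+)+C\eta .
\]
We bound the first term by \eqref{eq:grid}, and the next two by the lower bound just proved.
\end{proof}

We write $\Xi_i$ for the variable of Lemma~\ref{lem:slab} associated with the slab $[i\eta,(i+3)\eta]$. Those $\Xi_i$ with indices in one residue class modulo $7$ are independent. The prefactor $\eta^\eps$ in \eqref{eq:slab} now gives exponential moments of every order.

\begin{prop}\label{prop:uniform}
For all $K,\lambda\ge1$ there are $C$ and $t_0$ with the following property. For $t\ge t_0$ there is a random variable $\Xi_*\ge0$ with $\E e^{\lambda\Xi_*}\le C$ such that
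\[
|S^t(s,x;r,y)|\le\Xi_*+C\log(2+|x|+|y|)
\]
for all $x,y\in\R^d$ and all $s,r\in[-K,K]$ with $r-s\ge1/K$.
\end{prop}

\begin{proof}
Let $C_0$ be the constant in Lemma~\ref{lem:slab}. Fix $\eta\le1/(8K)$ such that $7\lambda C_0\eta^\eps\le1/2$, and set $t_0=8/\eta$. Put $\Xi_*=C_0\eta^\eps\sum_{|i|\le K/\eta+1}\Xi_i$. H\"older's inequality over the seven residue classes gives $\E e^{\lambda\Xi_*}\le C$.

Divide $[s,r]$ into equal pieces of duration in $[\eta,2\eta]$. A piece starting at time $\tau$ lies in the slab with index $\lfloor\tau/\eta\rfloor$, and these indices are distinct. The lower bound follows from \eqref{eq:polygon} with all $\phi_j=0$. For the upper bound, take the intermediate points on a maximizer, and let $\rho=\max_j|\phi_j|$. The kinetic term in \eqref{eq:polygon} is at least $\rho^2/(4K)$, so
\[
S^t(p,q)\le\Xi_*+C\log(2+|x|+|y|)+\Big[C\log(2+\rho)-\frac{\rho^2}{4K}\Big].
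\]
The last bracket is bounded above uniformly in $\rho$.
\end{proof}

Taking $K=2$ and $\lambda=1$, we get $\|S_s\|\le CQ(t)$ for $t\le s\le2t$ and $t\ge t_0$. Hence
\begin{equation}\label{eq:doubling}
Q(2t)\le CQ(t)\qquad\text{for all }t\ge1 .
\end{equation}

\subsection{Confinement and equicontinuity}

In this subsection the constants may depend on $K$. Let $\rho_K\ge1$ be the least number such that every maximizer with endpoints in $\cD_K$ stays in $\{|x|\le\rho_K\}$.

\begin{lem}\label{lem:confine}
For large $t$, we have $\Pm(\rho_K>u)\le Ce^{-cu^2}$ for all $u>0$.
\end{lem}

\begin{proof}
Let $z=(\tau,v)$ lie on a maximizer from $p$ to $q$. Put $p^-=(s-1,x)$ and $q^+=(r+1,y)$. Concatenating paths gives
\[
L^t(p^-,p)+L^t(p,q)+L^t(q,q^+)\le L^t(p^-,z)+L^t(z,q^+).
\]
We apply Proposition~\ref{prop:uniform} with $K+1$ in place of $K$ and $\lambda=1$. The left side is at least $-3\Xi_*-C$. The right side is at most $2\Xi_*+C\log(2+|v|)-c|v-x|^2$. Hence $|v|^2\le C(1+\Xi_*)$.
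\end{proof}

\begin{lem}\label{lem:equi}
For all sufficiently small $\delta>0$ and all $t\ge t_0(K,\delta)$,
\[
\E\sup|L^t(p,q)-L^t(p',q')|\le C\delta^{\eps/4},
\]
where the supremum is over $(p,q),(p',q')\in\cD_K$ with $|p-p'|\le\delta$ and $|q-q'|\le\delta$.
\end{lem}

\begin{proof}
Let $\eta=\delta^{1/3}$. Let $z$ and $z'$ be the points at times $s+3\eta/2$ and $r-3\eta/2$ on a maximizer from $p$ to $q$. Then
\[
L^t(p',q')-L^t(p,q)\ge[L^t(p',z)-L^t(p,z)]+[L^t(z',q')-L^t(z',q)].
\]
The four pairs on the right have durations in $[\eta,2\eta]$ and positions bounded by $\rho_K$. The terms $\PP$ in each bracket differ by at most $C\rho_K^2\delta/\eta^2=C\rho_K^2\eta$. By Lemma~\ref{lem:slab}, each term $S^t$ has absolute value at most
\[
C\eta^\eps\Big[\max_{|i|\le K/\eta+1}\Xi_i+\log(2+2\rho_K/\eta)\Big].
\]
The same bound holds with the roles of $(p,q)$ and $(p',q')$ exchanged. Since $\E\max_i\Xi_i\le C\log(1/\eta)$, Lemma~\ref{lem:confine} gives the claim.
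\end{proof}

\subsection{Passing to the limit}

\begin{prop}\label{prop:compact}
Every sequence $t_n\to\infty$ has a subsequence along which $L^{t_n}$ converges to a field $\fL$ satisfying \ref{P1}--\ref{P4}. The field $\fS=\fL+\PP$ obeys the bound in Proposition~\ref{prop:uniform} for all $K$ and $\lambda$.
\end{prop}

\begin{proof}
We interpolate $L^{t_n}$ on grids whose mesh tends to zero slowly. By Lemma~\ref{lem:equi}, this gives continuous fields that differ from $L^{t_n}$ by $o(1)$ in probability on each $\cD_K$. They are tight by Proposition~\ref{prop:uniform}, Lemma~\ref{lem:equi} and the Arzel\`a--Ascoli theorem. We pass to a subsequence along which they converge jointly with the variables $\rho_K$ and $\Xi_*$, for all integers $K$ and $\lambda$. By Skorokhod's theorem, we may assume that the convergence is almost sure.

The bound in Proposition~\ref{prop:uniform} passes to the limit, as does that in Lemma~\ref{lem:equi}. Applying the Borel--Cantelli lemma to the latter along dyadic $\delta$ gives H\"older continuity. This proves \ref{P1}. The composition law holds for $L^{t_n}$, and for endpoints in $\cD_K$ its maximum is attained in the ball of radius $\rho_K$. These radii converge, so \ref{P2} follows. Independence in time and the symmetries in \ref{P4} hold for the finite-dimensional distributions of $S^t$, and hence for those of $\fS$.

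It remains to prove the spatial part of \ref{P3}. On the event $\rho_K<|z|/2$, the restriction of $L^t$ to $\cD_K$ is unchanged if we delete all points of $\Pi$ at distance at least $|z|/2$ from the time axis. The same holds for the translate by $z$. The two truncated fields are independent. Lemma~\ref{lem:confine} therefore gives the total variation bound for $L^t$. It passes to the limit, since total variation distance is lower semicontinuous under weak convergence.
\end{proof}

By Proposition~\ref{prop:uniform}, all exponential moments of $\sup_{\cD_K}|S^{t_n}|$ are bounded for large $n$. We use the resulting uniform integrability below without further comment.

\section{Non-degeneracy along record scales}\label{sec:nondeg}

In this section, we first show that a limit which is degenerate in any of several senses vanishes identically. We then show that limits along record scales do not vanish, and complete the proofs.

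\subsection{Degenerate limits vanish}

Throughout this subsection, $\fL$ is any limit of $L^{t_n}$ as in Proposition~\ref{prop:compact}.

\begin{lem}\label{lem:constant}
If $\fS_\theta$ is almost surely constant for some $\theta>0$, then $\fS\equiv0$ almost surely.
\end{lem}

\begin{proof}
Suppose that $\fS_\theta=-b$. Since $\E S_t\le0$, we have $b\ge0$. By \ref{P4} and continuity, $\fS(0,x;\theta,y)=-b$ for all $x$ and $y$.

We first show that $b=0$. Let $B_j=j+[0,1)^d$ for $j\in\Z^d$, and define
\[
Z_n(\lambda)=\sum_{j\in\Z^d}\E\exp\Big(\lambda\sup_{x\in B_0,\,y\in B_j}L^{t_n}(0,x;\theta,y)\Big).
\]
By Proposition~\ref{prop:uniform} and dominated convergence,
\[
\lim_{n\to\infty}Z_n(\lambda)=e^{-\lambda b}\sum_{j\in\Z^d}\exp\Big(-\frac{\lambda\operatorname{dist}(B_0,B_j)^2}{2\theta}\Big).
\]
If $b>0$, we can fix $\lambda$ and then $n$ such that $Z_n(\lambda)<1$. Sum over the cubes visited by a maximizer at the times $\theta,2\theta,\dots,m\theta$. Independence and translation invariance give
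\[
\E\exp\big(\lambda L^{t_n}(0,0;m\theta,0)\big)\le Z_n(\lambda)^m\qquad\text{for all }m\ge1 .
\]
By Jensen's inequality, $\E S_{m\theta t_n}\le-cm$ for all $m$, with some $c>0$. This contradicts the definition of $\vv$. Thus $b=0$, and \ref{P2} gives $\fS_{m\theta}=0$ for all $m$.

Now let $\theta'>0$ and take $m$ with $m\theta>\theta'$. Define
\[
X(z)=\fS(0,0;\theta',z),\qquad X'(z)=\fS(\theta',z;m\theta,0).
\]
These processes are independent and stationary. By \ref{P2}, there is $c>0$ such that
\begin{equation}\label{eq:zero}
0=\max_z\,[X(z)+X'(z)-c|z|^2].
\end{equation}
Let $a$ and $a'$ be the essential suprema of $X(0)$ and $X'(0)$. Taking $z=0$ in \eqref{eq:zero} and using independence, we get $a+a'\le0$. By stationarity and continuity, $X\le a$ and $X'\le a'$ everywhere. So the maximum in \eqref{eq:zero} is attained at $z=0$, and $X(0)=a$ almost surely. By the first part of the proof, $\fS_{\theta'}=0$. The claim follows from \ref{P4} and continuity.
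\end{proof}

The next lemma concerns the gain from optimizing over the midpoint,
\[
G_\theta=\fS(0,0;2\theta,0)-\fS(0,0;\theta,0)-\fS(\theta,0;2\theta,0)\ge0 .
\]

\begin{lem}\label{lem:gain}
If $G_\theta$ is almost surely constant for some $\theta>0$, then $\fS\equiv0$ almost surely.
\end{lem}

\begin{proof}
Let $\Phi(z)=\fS(0,0;\theta,z)+\fS(\theta,z;2\theta,0)$. The two summands are independent, and each is stationary by shear invariance. Hence $\Phi$ is stationary. By Proposition~\ref{prop:compact}, it grows at most logarithmically. Suppose that $G_\theta=b$. By \ref{P2}, stationarity and continuity, almost surely
\begin{equation}\label{eq:supconv}
\max_z\Big[\Phi(z)-\frac{|z-v|^2}\theta\Big]=\Phi(v)+b\qquad\text{for all }v\in\R^d .
\end{equation}
Start from $v=0$ and move to a maximizer $m$ times. We reach a point $z_m$ with
\[
\Phi(z_m)\ge\Phi(0)+mb+\frac{|z_m|^2}{m\theta}\ge\Phi(0)+\frac{mb}2+\sqrt{2b/\theta}\,|z_m| .
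\]
If $b>0$, this contradicts the logarithmic growth of $\Phi$ as $m\to\infty$. Thus $b=0$. Then \eqref{eq:supconv} gives $|\Phi(z)-\Phi(v)|\le|z-v|^2/\theta$ for all $z$ and $v$, so $\Phi$ is constant in space.

The increments of the two summands of $\Phi$ are independent, have mean zero, and add up to zero. Hence they vanish. By translation invariance, $\fS(0,x;\theta,y)$ almost surely depends on neither $x$ nor $y$. In particular, $\fS_\theta$ equals all of its spatial translates. By \ref{P3}, it is independent of itself, and thus constant. Lemma~\ref{lem:constant} finishes the proof.
\end{proof}

\subsection{Record scales}

The function
\[
g(t)=t^{-\eps}Q(t)=\sup_{1\le s\le t}s^{-\eps}\|S_s\|
\]
is nondecreasing. We define $\cT$ to be the union of the intervals $(2^k,2^{k+1}]$, with $k\ge0$, for which $g(2^{k+1})>g(2^k)$.

\begin{prop}\label{prop:records}
The set $\cT$ has positive logarithmic density. If $t_n\in\cT$ tend to infinity and $L^{t_n}\to\fL$, then $\fS$ does not vanish identically.
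\end{prop}

\begin{proof}
Since $\E X^2\le2\|X\|^2$, Proposition~\ref{prop:growth} gives $g(t)\ge ct^\eps$. By \eqref{eq:doubling}, $g(2t)\le Cg(t)$. So for large $m$, the function $g$ must increase on at least $cm$ of the first $m$ dyadic intervals. This is the first claim.

Let $t_n\in(2^k,2^{k+1}]\subset\cT$. The supremum defining $g(2^{k+1})$ is then a supremum over this interval. Hence there is $\theta_n\in[1/2,2]$ such that
\[
(\theta_nt_n)^{-\eps}\|S_{\theta_nt_n}\|\ge\tfrac12g(2^{k+1})\ge\tfrac12g(t_n).
\]
It follows that $\|S^{t_n}(0,0;\theta_n,0)\|\ge1/4$, and so $\E\exp(5|S^{t_n}(0,0;\theta_n,0)|)\ge2$. Along a subsequence, $\theta_n$ converges to some $\theta$. By uniform integrability, $\E e^{5|\fS_\theta|}\ge2$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $t_n\in\cT$ tend to infinity. By Proposition~\ref{prop:compact}, along a subsequence $L^{t_n}$ converges to a field $\fL$ satisfying \ref{P1}--\ref{P4}. By Proposition~\ref{prop:records} and Lemmas~\ref{lem:constant} and~\ref{lem:gain}, neither $\fS_\theta$ nor $G_\theta$ is almost surely constant, for any $\theta>0$.

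In particular, $\Var\fS_\theta>0$ and $\E G_\theta>0$. The latter gives $2\E\fS_\theta<\E\fS_{2\theta}\le0$. The variable $G_\theta$ is a linear functional of $\fL$ that is nonnegative and not constant, so $\fL$ is not Gaussian. If $y\mapsto\fS(0,0;\theta,y)$ were almost surely constant, then by time reversal the function $\Phi$ in Lemma~\ref{lem:gain} would be constant, and we would have $G_\theta=0$.

Finally, we change the normalization. The ratios $a_n=\sigma(t_n)/Q(t_n)$ converge to $a=(\Var\fS_1)^{1/2}>0$, and
\[
\mathcal L_{t_n}(s,x;r,y)=a_n^{-1}L^{t_n}(s,\sqrt{a_n}\,x;r,\sqrt{a_n}\,y).
\]
So $\mathcal L_{t_n}$ converges to the corresponding rescaling of $\fL$. The rescaling preserves all the properties above and makes the variance at duration one equal to $1$. Every limit of $\mathcal L_t$ along $\cT$ arises in this way, as we may always pass to a further subsequence.
\end{proof}

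\begin{proof}[Proof of Theorem~\ref{thm:height}]
The rescaled solution equals $\sup_x[f_n(x)+\mathcal L_{t_n}(0,x;r,y)]$. Any subsequence has a further subsequence for which we can use the coupling in the proof of Proposition~\ref{prop:compact}. Let $(r,y)$ range over a compact subset of $(0,\infty)\times\R^d$. By Proposition~\ref{prop:uniform} and the growth bound on $f_n$, the expression in brackets is at most $C'-c|x|^2$, with an almost surely finite $C'$ that does not depend on $n$. Its value at $x=0$ is bounded below uniformly in $n$. Thus the supremum may be restricted to a ball independent of $n$, on which both terms converge uniformly.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:relations}]
By the definition of $Q$ and Lemma~\ref{lem:confine}, for all large $t$,
\begin{equation}\label{eq:upper}
\sigma(t)\le CQ(t),\qquad\Delta(t)\le CQ(t),\qquad w(t)^2\le CtQ(t).
\end{equation}
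We claim that the reverse inequalities hold for large $t\in\cT$. If one of them failed, it would fail along a sequence $t_n\in\cT$ with $L^{t_n}\to\fL$, with the ratio of the two sides tending to zero. In the first case we would get $\Var\fS_1=0$, and in the second $\E\fS_1=0$. In the third case, the rescaled midpoint of the maximizer would tend to zero in probability, giving $G_{1/2}=0$. All three were excluded in the proof of Theorem~\ref{thm:main}. This proves the claim, and hence the comparisons in the theorem. The tail bound follows from $\|S_t\|\le Q(t)\le C\sigma(t)$.

It remains to compare the exponents. If $t\notin\cT$ is large and $t'$ is the largest element of $\cT$ below $t$, then $g(t)=g(t')\ge1$. Hence
\[
\frac{\log Q(t)}{\log t}\le\frac{\log Q(t')}{\log t'} .
\]
So the upper limit of $\log Q(t)/\log t$ is attained along $\cT$. By \eqref{eq:upper} and its reverse on $\cT$, all three quantities in the theorem equal this upper limit. It is at least $2\eps$ by Proposition~\ref{prop:growth}.
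\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:exponent}]
We average over scales, following Furstenberg \cite{Fur}. Let
\[
\alpha_k=\log_2\big(g(2^{k+1})/g(2^k)\big)\in[0,C]\quad\text{for }k\ge0,
\]
and put $\alpha_k=0$ for $k<0$. The averages of $\alpha_0,\dots,\alpha_{m-1}$ have lower limit at least $\eps$. Consider the empirical measures of the first $m$ shifts of $(\alpha_k)$ in $[0,C]^\Z$. Any limit point of these measures is shift-invariant, and is supported on the set of limits of shifts by $k\to\infty$. Its zeroth coordinate has positive mean, so some ergodic component has mean $\bar\alpha>0$.

By the ergodic theorem, we find integers $k_n\to\infty$ and a sequence $(b_j)_{j\in\Z}$ such that $\alpha_{k_n+j}\to b_j$ for each $j$, and the averages of $(b_j)$ in both directions converge to $\bar\alpha$. After a shift, we may assume that $b_0>0$. Put $t_n=2^{k_n+1}$, which lies in $\cT$ for large $n$, and pass to a subsequence along which $L^{t_n}\to\fL$. With $\chi_*=\eps+\bar\alpha$, we have
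\[
q_j:=\lim_{n\to\infty}\frac{Q(2^jt_n)}{Q(t_n)}=2^{j\chi_*+o(|j|)}\qquad\text{as }j\to\pm\infty .
\]
By \eqref{eq:upper}, $(\Var\fS_\theta)^{1/2}\le Cq_j$ for all $\theta\le2^j$. If $b_j>0$, then $2^jt_n\in\cT$ for large $n$, so the reverse of \eqref{eq:upper} gives $(\Var\fS_{2^j})^{1/2}\ge cq_j$. Since $\bar\alpha>0$, the gaps between consecutive indices $j$ with $b_j>0$ have length $o(|j|)$. This proves the claim for $\fL$. The change of normalization from $Q$ to $\sigma$ only multiplies the variances by a constant.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:transport}}\label{app}

We may take $W=\{1,\dots,k\}$. We use the partial sums $X_0=0$ and $X_j=y_1+\dots+y_j$ as coordinates. The restricted measure then has a density of the form
\[
\psi(X_0,\dots,X_k)=\prod_{0\le i<j\le k}\psi_{ij}(X_j-X_i),
\]
where each $\psi_{ij}$ is log-concave. We regard $\psi$ as a function of all $k+1$ variables. It is log-concave, and it is invariant under adding a constant to all variables. Moreover, it satisfies
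\begin{equation}\label{eq:MTP}
\psi(X\vee X')\,\psi(X\wedge X')\ge\psi(X)\,\psi(X'),
\end{equation}
because each factor does. For $0\le j<k$, let $\psi_j(X_0,\dots,X_j,X_k)$ be the integral of $\psi$ over $X_{j+1},\dots,X_{k-1}$. These marginals are finite and translation-invariant. They are log-concave by \cite{Pre}, and they satisfy \eqref{eq:MTP} by \cite[Proposition 3.2]{KR}. In particular, $f(u)=\psi_0(0,u)$ is log-concave.

For $1\le j<k$, consider the conditional law of $X_j$ given $(X_0,\dots,X_{j-1},X_k)$. By \eqref{eq:MTP} for $\psi_j$, it increases in the likelihood ratio order, and hence stochastically, as the conditioning variables increase. Adding $a$ to all the conditioning variables shifts it by $a$.

Set $X_0=X_0'=0$, $X_k=u$ and $X_k'=u-a$. For $j=1,\dots,k-1$ in turn, sample $X_j$ and $X_j'$ from their conditional laws by applying the two quantile functions to the same uniform variable. Then $X\sim\nu^u$ and $X'\sim\nu^{u-a}$. Suppose that $X_i'\le X_i\le X_i'+a$ for $i\in\{0,\dots,j-1,k\}$. Comparing $X$ first with $X'$ and then with $X'+a$ shows that the same holds for $i=j$. By induction,
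\[
0\le X_j-X_j'\le a\qquad\text{for all }j .
\]
Thus each initial sum $X_j$ and each terminal sum $X_k-X_j$ drops by an amount in $[0,a]$. The conditional laws have no atoms, so the uniform variables are measurable functions of $X$. Hence $X'$ is a function of $X$, jointly measurable in $u$, $a$ and the thresholds.\qed

\end{document}
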